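\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\aaaa}{\mathfrak{a}}
\newcommand{\naaa}{\mathfrak{n}}
\newcommand{\aca}{\aaaa_\C^*}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\Ree}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ext}{\mathit{ext}}
\newcommand{\res}{\mathit{res}}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{ddd}[prop]{Definition}
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{ass}[prop]{Assumption}
\newtheorem{prob}[prop]{Problem}

\title{Eisenstein series and scattering matrices\\ for Anosov groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

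\section{The extension problem}\label{sec1}

Throughout, $G=KAN$ is a non-compact connected linear real semisimple Lie group with a fixed Iwasawa decomposition $g=\kappa(g)a(g)n(g)$. Put $M=Z_K(A)$, $P=MAN$, $X=G/K$ and $\partial X=G/P=K/M$, with base point $o=P$. The symbols $\aaaa$, $\naaa$, $\bar N$, $\rho$ have their usual meaning. Elements of the Weyl group $W$ are represented in $N_K(A)$, and $w_0$ is the longest one. Two points of $\partial X$ are \emph{transverse} if the pair lies in the open $G$-orbit of $\partial X\times\partial X$. For each $g$ we fix a Cartan decomposition $g=k_ga_gk_g'$ with $a_g$ in the closed positive chamber, and we set $y_g:=k_go$.

We use the conventions of Bunke and Olbrich \cite{BO95}. An irreducible unitary representation $\sigma$ of $M$ and $\lambda\in\aca$ give the representation $\sigma_\lambda(man)=\sigma(m)a^{\rho-\lambda}$ of $P$ and a homogeneous bundle $V(\sigma_\lambda)$ over $\partial X$. Its sections are functions on $K$, and $G$ acts on them by $\pi=\pi^{\sigma,\lambda}$,
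$$(\pi(g^{-1})f)(k)=a(gk)^{\lambda-\rho}f(\kappa(gk))\ .$$
We write $H^{\sigma,\lambda}_\infty$ for the smooth sections and $H^{\sigma,\lambda}_{-\infty}=(H^{\tilde\sigma,-\lambda}_\infty)'$ for the distribution sections. Restriction to $K$ makes these spaces independent of $\lambda$. The Banach space $C^l$ has the norm $\|f\|_l=\sum_{p\le l}\sup|\nabla^pf|$, formed with $K$-invariant metrics and connections, and $C^{-l}$ is the dual space. Reducible $\sigma$ are covered by taking direct sums.

A family of continuous maps is \emph{meromorphic} if it is locally of the form $\Phi+\Psi/d$, with $\Phi,\Psi$ holomorphic families and $d\not\equiv0$ a holomorphic function. It has \emph{finite dimensional singularities} if $\Psi$ can be chosen of bounded finite rank. The normalized Knapp--Stein operators
$$J_w:H^{\sigma,\lambda}_{\pm\infty}\rightarrow H^{\sigma^w,w\lambda}_{\pm\infty}$$
are $G$-equivariant and meromorphic, with a scalar denominator on every ball. They satisfy $J_1=\id$ and $J_{w_1w_2}=J_{w_1}J_{w_2}$ for $w_i\in N_K(A)$, and they are unitary for imaginary $\lambda$ (\cite{KS}, \cite[Ch.~10]{Wa}).

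Let $\Gamma\subset G$ be an infinite discrete subgroup.
\begin{ass}\label{dom}
$\Gamma$ acts freely, properly and cocompactly on a non-empty open set $\Omega\subset\partial X$.
\end{ass}
Put $B=\Gamma\backslash\Omega$ and $V_B(\sigma_\lambda)=\Gamma\backslash V(\sigma_\lambda)|_\Omega$. Choose $0\le\chi\in C_c^\infty(\Omega)$ with $\sum_{\gamma\in\Gamma}\chi\circ\gamma=1$ on $\Omega$. Complex powers of the positive invariant sections $\sum_\gamma\pi^{1,\mu}(\gamma)\chi$, $\mu\in\aaaa^*$, identify the bundles $V_B(\sigma_\lambda)$ with each other, so holomorphic families of sections on $B$ make sense. Restriction to $\Omega$ is a map $\res:{}^\Gamma H^{\sigma,\lambda}_{-\infty}\to C^{-\infty}(B,V_B(\sigma_\lambda))$. Where it converges, the series
\begin{equation}\label{series}
\ext(\phi)=\sum_{\gamma\in\Gamma}\pi(\gamma)(\chi\phi)
\end{equation}
is a right inverse of $\res$. It is the extension map of \cite{BO95}.

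\begin{prob}\label{problem}
Continue (\ref{series}) to a meromorphic family of right inverses of $\res$ on all of $\aca$.
\end{prob}

Theorem 3.1 of \cite{BO95} asserts a solution when $G$ belongs to a series of groups of equal real rank. The later paper \cite{BO00} solves the problem for convex cocompact groups in rank one, apart from groups with exponent $\delta_\Gamma\ge0$ acting on the Cayley plane. Our aim is to impose no condition on $G$. Some condition on $\Gamma$ is unavoidable: in Section \ref{sec6} we show that Assumption \ref{dom} alone is insufficient in every group of rank at least two, and also in $SO_0(3,1)$. We use the following one.

\begin{ass}\label{anosov}
$\Gamma$ is Borel Anosov. That is, it has a finite symmetric generating set $\cS$ with word length $|\cdot|$, and there are $c,C>0$ with $\alpha(\log a_\gamma)\ge c|\gamma|-C$ for all $\gamma\in\Gamma$ and all positive roots $\alpha$.
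\end{ass}

In rank one this means that $\Gamma$ is convex cocompact. In higher rank, a torsion-free Borel Anosov group has a domain $\Omega$ as in \ref{dom} as soon as $G$ has a non-compact simple factor not of type $A_1$, $B_2$ or $G_2$ \cite{KLP1}. Hitchin groups in $SL(n,\mathbb R)$, $n\ge3$, are examples.

Under Assumption \ref{anosov} we solve Problem \ref{problem} for smooth $\phi$ in every $G$ (Theorem \ref{main}). In rank one, the Cayley plane included, we solve it for all distributions $\phi$ and obtain the functional equations of the scattering matrix (Theorem \ref{rankone}). In higher rank distributions cannot be admitted in general, see Section \ref{sec6}. One point remains incomplete: in higher rank we prove the composition law of the scattering matrices only for small groups (Proposition \ref{unit}).

We do not assume that (\ref{series}) converges for any $\lambda$. Instead we consider
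$$\Pi(z,\lambda):=\sum_{\gamma\in\Gamma}z^{|\gamma|}\pi^{\sigma,\lambda}(\gamma)=\sum_{\gamma\in\Gamma}z^{|\gamma|}\pi^{\sigma,\lambda}(\gamma^{-1})\ .$$
The norm of $\pi(\gamma)$ on each $C^l$ grows at most exponentially in $|\gamma|$. So this series converges for small $z\in\C$, locally uniformly in $\lambda$. Its transpose is the same series for $(\tilde\sigma,-\lambda)$.

\begin{ddd}
Suppose that $\Pi(z,\lambda)$ continues meromorphically to $\{|z|<2\}\times\aca$, and that its polar set does not contain $\{z=1\}$. Then $\Pi:=\Pi(1,\lambda)$ is called the Abel sum. We call $\lambda$ regular if $(1,\lambda)$ is not in the polar set.
\end{ddd}

By Abel's theorem, $\langle\Pi f,h\rangle=\sum_\gamma\langle\pi(\gamma)f,h\rangle$ whenever $\lambda$ is regular and the right-hand side converges absolutely. For $f,h$ compactly supported in $\Omega$ the sum is finite. Hence $\Pi(\chi\phi)$ restricts to $\phi$ on $\Omega$. What has to be proved is that $\Pi$ exists and is $\Gamma$-invariant.

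\section{Transfer operators}\label{sec2}

Assumption \ref{anosov} is in force until the end of Section \ref{sec5}. The constants $c,C>0$ may change from line to line, but they never depend on $\gamma$.

We use the following properties of Anosov groups \cite{KLP2,BPS,GGKW}. The group $\Gamma$ is word hyperbolic. There is a continuous equivariant map $\xi:\partial\Gamma\to\partial X$ which sends distinct points to transverse points. If $\gamma_n\to\eta\in\partial\Gamma$, then $y_{\gamma_n}\to\xi(\eta)$. Put $\Lambda_\Gamma=\xi(\partial\Gamma)$.

Let $D,F\subset\partial X$ be compact and \emph{mutually transverse}, i.e.\ every point of $D$ is transverse to every point of $F$. For all but finitely many $\gamma$ the element $a_\gamma$ is regular, and then $y_{\gamma^{-1}}=k_\gamma'^{-1}w_0o$. If $y_{\gamma^{-1}}\in F$, then $k'_\gamma D$ lies in a fixed compact subset of the chart $\bar No$. In exponential coordinates $a_\gamma$ acts on this chart as a linear map of norm at most $Ce^{-c|\gamma|}$, and
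$$(\pi^{\tau,\nu}(a_\gamma^{-1})f)(\bar n)=a_\gamma^{\nu-\rho}f(a_\gamma\bar na_\gamma^{-1})\ .$$
This gives the first part of the next lemma.

For the second part, note that any two points of $\partial X$ are transverse to a common third point. By compactness there is an $x$, taken from a fixed finite set, which is uniformly transverse to $y_{\gamma^{-1}}$ and to $y_{(g\gamma)^{-1}}$. By the first part, $\gamma x$ is exponentially close to $y_\gamma$, and $g\gamma x$ is exponentially close to $y_{g\gamma}$.

\begin{lem}\label{contr}
(1) Let $D,F$ be mutually transverse compact sets. If $y_{\gamma^{-1}}\in F$ and $x=kM\in D$, then
$$\|d\gamma(x)\|+\dist(\gamma x,y_\gamma)\le Ce^{-c|\gamma|}\ ,\qquad|\log a(\gamma k)-\log a_\gamma|\le C\ ,$$
and the $C^l$-norm of $\pi^{\tau,\nu}(\gamma^{-1})f$ on $D$ is at most $C_la_\gamma^{\Ree\nu-\rho}\|f\|_l$, locally uniformly in $\nu$.\\
(2) For $g\in\Gamma$ we have $\dist(gy_\gamma,y_{g\gamma})\le C_ge^{-c|\gamma|}$, with $c$ independent of $g$.
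\end{lem}

Next we consider finite sums
\begin{equation}\label{Mdef}
\cM_\nu=\sum_ph_p\,\pi^{\tau,\nu}(g_p^{-1})\otimes E_p
\end{equation}
acting on tuples of sections. Here $g_p\in G$, the $E_p$ are constant matrices, and $h_p\in C^\infty(\partial X)$. We call $\cM_\nu$ \emph{contracting} if $\|dg_p(kM)\|\le\frac12$ and $a(g_pk)^\rho\ge2$ for all $kM\in\supp h_p$.

Let $\cM_\nu$ be contracting, let $\nu$ vary in an open ball $O\subset\aca$ centred at $0$, and let $|z|<z_0$, where $z_0>1$ is given. The chain rule yields
$$\|\cM_\nu f\|_l\le C2^{-l}\|f\|_l+C_l\|f\|_{l-1}\ ,$$
where $C$ does not depend on $l$. Let $Y=\int_K\varphi(k)\pi(k)dk$, where $\varphi\ge0$ is $K$-finite and has integral one. This operator is independent of $\nu$, its range is a finite dimensional space $E$ of smooth sections, and $\|1-Y\|\le2$ on $C^l$. If $\varphi$ is concentrated near $1$, then $1-Y:C^l\to C^{l-1}$ has arbitrarily small norm. So there is an $l_0$ such that for each $l\ge l_0$ some $Y=Y_l$ satisfies $\|z\cM_\nu(1-Y)\|\le\frac12$ on $C^l$.

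Fix $Y=Y_{l_0}$. Then $1-z\cM_\nu(1-Y)$ has a holomorphic inverse $Q$ on $C^{l_0}$. On $C^l$, $l>l_0$, this operator is injective and differs from an invertible one by an operator of finite rank. So $Q$ is holomorphic on $C^l$ too. With $Q_1=zQ\cM_\nu|_E$ we obtain
$$(1-z\cM_\nu)^{-1}=Q+Q_1(1-YQ_1)^{-1}YQ\ ,\qquad d(z,\nu):=\det\nolimits_E(1-YQ_1)\ .$$
The function $d$ vanishes exactly where $1-z\cM_\nu$ is not injective on $C^{l_0}$. For $\nu=-t\rho$ the norm of $\cM_\nu$ on $C^0$ is $O(2^{-t})$. Thus $d(1,-t\rho)\ne0$ for large $t$, provided that $-t\rho\in O$. We have proved

\begin{lem}\label{fred}
Let $\cM_\nu$ be contracting and let the ball $O$ be large enough. Then on $\{|z|<z_0\}\times O$ we have $(1-z\cM_\nu)^{-1}=\Phi+\Psi/d$, where $\Phi,\Psi$ are holomorphic on $C^l$ for all $l\ge l_0$, the rank of $\Psi$ is bounded, $d(0,\cdot)=1$ and $d(1,\cdot)\not\equiv0$.
\end{lem}

We now code the elements of $\Gamma$. By Cannon's theorem (\cite{Ca}, \cite[Ch.~9]{GH}) there is a finite directed graph with edges labelled by $\cS$ and with a vertex $*$, from which all vertices can be reached, having the following property. Assign to a path with successive labels $s_1,\dots,s_n$ the element $s_n\cdots s_1$. Then the paths of length $n$ starting at $*$ correspond bijectively to the elements of word length $n$.

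Let $i(\gamma)$ be the end point of the path of $\gamma$. For a vertex $i$ put $\Gamma_i=\{\gamma:i(\gamma)=i\}$, and let $\Gamma^i$ be the set of elements given by paths which start at $i$. If $\gamma\in\Gamma_i$ and $\delta\in\Gamma^i$, then $|\delta\gamma|=|\delta|+|\gamma|$, so the Gromov product of $\delta^{-1}$ and $\gamma$ is zero. Therefore $\Gamma_i$ and $(\Gamma^i)^{-1}$ have no common accumulation point in $\partial\Gamma$. The images under $\xi$ of their accumulation sets thus have mutually transverse compact neighbourhoods $D_i$ and $F_i$. Choose a smooth function $\chi_i$, supported in $D_i$ and equal to $1$ near the first of these images. There is an $\epsilon>0$ such that for all but finitely many $\gamma$
\begin{equation}\label{cut}
\chi_{i(\gamma)}=1\ \mbox{ on the $\epsilon$-ball around }y_\gamma\ .
\end{equation}
On tuples $\psi=(\psi_i)$ of sections of $V(\tau_\nu)$, indexed by the vertices, define
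$$(L_\nu\psi)_i=\chi_i\sum_{i\stackrel{s}{\to}j}\pi(s^{-1})\psi_j\ .$$
The $i$-th component of $L^n_\nu\psi$ is a sum of terms $h\,\pi(\delta^{-1})\psi_j$ with $\delta\in\Gamma^i$, $|\delta|=n$ and $\supp h\subset D_i$. By Lemma \ref{contr}, $L_\nu^n$ is contracting for large $n$. Since
$$(1-zL_\nu)^{-1}=(1+zL_\nu+\dots+z^{n-1}L_\nu^{n-1})(1-z^nL_\nu^n)^{-1}\ ,$$
the conclusion of Lemma \ref{fred} holds for $L_\nu$, with $z_0=2$.

Fix a number $b\ge4\,\#\cS$. By Assumption \ref{anosov} we have $a_\gamma^{\Ree\nu-\rho}\le Cb^{-|\gamma|}$ for $\nu$ in a bounded neighbourhood $O_-$ of $-t\rho$, if $t$ is large. From now on $O\supset O_-$ is an arbitrarily large ball centred at $0$. Let $U\subset O$ be the complement of the zero set of a holomorphic function $\not\equiv0$. It is connected and dense. Let $l\ge l_0$.

\begin{ddd}\label{adm}
Let $T_\gamma=T_\gamma(\nu)$, $\gamma\in\Gamma$, $\nu\in U$, be holomorphic families of bounded maps from $C^l(\partial X,V(\tau_\nu))$ to a Banach space. We call $(T_\gamma)$ admissible if the following holds.
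\begin{enumerate}
\item[(a)] For every $g\in\Gamma$ we have $\|T_{g\gamma}-T_\gamma\pi(g^{-1})\|\le C_gb^{-|\gamma|}$, locally uniformly in $\nu$.
\item[(b)] For every $\epsilon>0$ and all but finitely many $\gamma$, the value $T_\gamma\psi$ depends only on the restriction of $\psi$ to the $\epsilon$-ball around $y_\gamma$.
\end{enumerate}
\end{ddd}

Let $(T_\gamma)$ be admissible. By (a), $\|T_\gamma\|$ grows at most exponentially. So for small $z$ we can define $\Sigma^\sharp\psi=\sum_\gamma z^{|\gamma|}T_\gamma\psi_{i(\gamma)}$ on tuples. Every element $\ne1$ of $\Gamma$ is uniquely of the form $s\gamma$ with an edge $i(\gamma)\stackrel{s}{\to}j$. Hence $\Sigma^\sharp(1-zL_\nu)=R$, where
$$R\psi=T_1\psi_*+\sum_\gamma z^{|\gamma|+1}\sum_{i(\gamma)\stackrel{s}{\to}j}\Big(T_{s\gamma}\psi_j-T_\gamma\big(\chi_{i(\gamma)}\pi(s^{-1})\psi_j\big)\Big)\ .$$
By (b) and (\ref{cut}) the factor $\chi_{i(\gamma)}$ can be dropped for all but finitely many $\gamma$. Then (a) shows that $R$ is holomorphic on $\{|z|<2\}\times U$. With the diagonal embedding $\Delta$ of sections into tuples we get
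\begin{equation}\label{sum}
\Sigma(z,\nu):=\sum_\gamma z^{|\gamma|}T_\gamma=R\,(1-zL_\nu)^{-1}\Delta\ .
\end{equation}

We claim that $\sum_\gamma\|T_\gamma\|<\infty$ for $\nu\in U\cap O_-$. Let $s_1,\dots,s_n$ be the labels of the path of $\gamma$, and put $\gamma_p=s_p\cdots s_1$, $\delta_p=s_n\cdots s_{p+1}$. For fixed $p_0\le n$,
$$T_\gamma=T_{\gamma_{p_0}}\pi(\delta_{p_0}^{-1})+\sum_{p_0<p\le n}\big(T_{\gamma_p}-T_{\gamma_{p-1}}\pi(s_p^{-1})\big)\pi(\delta_p^{-1})\ .$$
If $p_0$ is large, then (b), (\ref{cut}) and Lemma \ref{contr}(2) allow us to replace each $\pi(\delta_p^{-1})$ by $\chi_{i(\gamma_p)}\pi(\delta_p^{-1})$. By Lemma \ref{contr}(1) the latter has norm at most $Cb^{-(n-p)}$. Together with (a) this gives $\|T_\gamma\|\le Cnb^{-n}$, and the claim follows.

For these $\nu$ we may rearrange the series, and we find
\begin{equation}\label{shift}
\Sigma(1,\nu)\pi(g^{-1})-\Sigma(1,\nu)=\sum_\gamma\big(T_\gamma\pi(g^{-1})-T_{g\gamma}\big)\ ,\qquad g\in\Gamma\ .
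\end{equation}
By (a) the right-hand side converges on all of $U$, so the identity persists there. We summarize.

\begin{prop}\label{summation}
If $(T_\gamma)$ is admissible, then $\Sigma(z,\nu)=\Phi+\Psi/d$ on $\{|z|<2\}\times U$, with $\Phi,\Psi$ holomorphic and $\Psi$ of bounded rank. The denominator $d$ depends only on $L_\nu$ and $O$. It is holomorphic on $\{|z|<2\}\times O$, with $d(0,\cdot)=1$ and $d(1,\cdot)\not\equiv0$. The family $\Sigma(1,\nu)$ is the meromorphic continuation of $\sum_\gamma T_\gamma$, which converges absolutely on $U\cap O_-$, and it satisfies (\ref{shift}).
\end{prop}

\section{The transverse case}\label{sec3}

Let $\Omega_0$ be the open set of points which are transverse to all points of $\Lambda_\Gamma$. For $\theta\in C_c^\infty(\Omega_0)$ consider $T_\gamma=\theta\,\pi^{\sigma,\lambda}(\gamma^{-1}):C^l\to C^l$. In Definition \ref{adm}(a) the difference is zero, and (b) follows from Lemma \ref{contr}(1). We apply Proposition \ref{summation} with $U=O$. The operators in (\ref{sum}) are the same for all $l\ge l_0$, and the right-hand side of (\ref{shift}) vanishes. Transposing the result for $(\tilde\sigma,-\lambda)$ gives the second statement below.

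\begin{prop}\label{trans}
The Abel sum $\theta\Pi:H_\infty^{\sigma,\lambda}\to H_\infty^{\sigma,\lambda}$ exists and is meromorphic on $\aca$ with finite dimensional singularities. It satisfies $\theta\Pi\pi(g)=\theta\Pi$ for $g\in\Gamma$. The Abel sum $\Pi\theta:H_{-\infty}^{\sigma,\lambda}\to{}^\Gamma H_{-\infty}^{\sigma,\lambda}$ exists, is meromorphic with finite dimensional singularities, and is given by the convergent series for $-\lambda\in O_-$.
\end{prop}

We turn to uniqueness. Let $x=\xi(\eta)\in\Lambda_\Gamma$, and let $(\gamma_n)$ be a geodesic ray from $1$ to $\eta$. The Gromov products of $\gamma_n^{-1}$ and $\gamma_n^{-1}\eta$ are bounded. So along a subsequence $y_{\gamma_n^{-1}}$ and $\gamma_n^{-1}x$ converge to transverse points. By Lemma \ref{contr}(1) there are $g\in\Gamma$ and a neighbourhood $U_x$ of $x$ such that $\|dg\|\le\frac12$ and $a(gk)^\rho\ge2$ on $g^{-1}U_x$.

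Cover $\Lambda_\Gamma$ by finitely many such neighbourhoods, with elements $g_p$. Choose subordinate functions $\theta_p$ whose sum is $1$ near $\Lambda_\Gamma$. Then $\cM f=\sum_p\pi(g_p^{-1})(\theta_pf)$ is a contracting operator on $H_\infty^{\tilde\sigma,-\lambda}$. If $u\in{}^\Gamma H^{\sigma,\lambda}_{-\infty}$ is supported in $\Lambda_\Gamma$, then $u\circ\cM=u$. Since $u$ is continuous on some $C^l$, Lemma \ref{fred} yields

\begin{lem}\label{uniq}
For $\lambda$ outside the zero set of a holomorphic function $\not\equiv0$ on $O$, no non-zero element of ${}^\Gamma H^{\sigma,\lambda}_{-\infty}$ is supported in $\Lambda_\Gamma$.
\end{lem}

Now let $G$ have rank one, so that $\Omega_0=\partial X\setminus\Lambda_\Gamma$, and let $\Omega=\Omega_0$. Proposition \ref{trans} with $\theta=\chi$ continues (\ref{series}) for all distributions $\phi$. By Lemma \ref{uniq}, $\res$ is injective for $\lambda$ outside a discrete set. Thus its right inverse $\ext$ is unique, and $\ext\circ\res=\id$ outside a discrete set. Define, as in \cite{BO95},
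\begin{equation}\label{scat}
S_w:=\res\circ J_w\circ\ext\ .
\end{equation}
Then $\ext\circ S_w=J_w\circ\ext$, and hence $S_{w^{-1}}S_w=\res\circ J_{w^{-1}}J_w\circ\ext=\id$.

For $\theta\in C_c^\infty(\Omega)$ the identity $\theta J_w\Pi(z,\lambda)\chi=\theta\Pi(z,w\lambda)J_w\chi$ holds for small $z$, and it continues to $z=1$. Therefore $S_w$ preserves smooth sections. Finally, $\ext(\phi)$ agrees with $\phi$ on $\Omega$, and in rank one the kernel of $J_w$ is smooth off the diagonal. So $S_w$ differs from $J_w$ locally by a smoothing operator. We have shown

\begin{theorem}\label{rankone}
Let $G$ have real rank one, the case of the Cayley plane included. Let $\Gamma$ be convex cocompact, and let $\Omega=\partial X\setminus\Lambda_\Gamma$ satisfy Assumption \ref{dom}. Then $\res$ has a unique meromorphic right inverse
$$\ext:C^{-\infty}(B,V_B(\sigma_\lambda))\to{}^\Gamma H^{\sigma,\lambda}_{-\infty}\ ,\qquad\lambda\in\aca\ .$$
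It continues (\ref{series}) and has finite dimensional singularities. The scattering matrix $S_w$ is meromorphic on $\aca$, acts on smooth and on distribution sections, and agrees locally with $J_w$ modulo smoothing operators. Its singularities are finite dimensional wherever $J_w$ is holomorphic, and
$$J_w\circ\ext=\ext\circ S_w\ ,\qquad S_{w^{-1}}\circ S_w=\id\ .$$
\end{theorem}

\section{The general case}\label{sec4}

Outside $\Omega_0$ the section $\pi(\gamma^{-1})f$ is not governed by the behaviour of $f$ near $y_\gamma$. We shall see that, up to a negligible error, it is governed by the jets at $y_\gamma$ of the whole tuple $Jf:=(J_wf)_{w\in W}$. Write $V=H_\infty^{\sigma,\lambda}$, and let $j^r_y$ denote the $r$-jet at $y$. The maps
$$\beta^r:=j^r_o\circ J$$
form a meromorphic family from $V$ to a finite dimensional space which does not depend on $\lambda$.

We need the following form of Casselman's comparison theorem \cite{LLY}. For a smooth admissible finitely generated Fr\'echet representation $V$ of moderate growth and $j\ge1$, the subspace $\naaa^jV$ is closed, and $V/\naaa^jV=V_K/\naaa^jV_K$, where $V_K$ denotes the $K$-finite vectors. This quotient is finite dimensional, because $V_K$ is finitely generated over $U(\naaa)$ by the theorem of Casselman and Osborne.

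Let $\cR$ be the root lattice, and let $h_0$ be the largest height of a root. The Casimir operator acts on $H^{\tau,\nu}_\infty$ by $\langle\nu,\nu\rangle+c_\tau$. Call $\lambda$ \emph{generic} if for all $w\in W$
\begin{itemize}
\item $J_w$ is holomorphic and invertible at $\lambda$,
\item $w\lambda-\lambda\notin\cR$ unless $w=1$,
\item $2\langle w\lambda,\mu\rangle\ne\langle\mu,\mu\rangle+c_\tau-c_{\sigma^w}$ for all $0\ne\mu\in\cR$ and all irreducible $\tau$.
\end{itemize}
Almost every $\lambda$ is generic. Fix such a $\lambda$.

We say that a continuous functional $u$ on $V$ has weight $\nu$ if $u\circ(\pi(H)-\nu(H))^n=0$ for all $H\in\aaaa$ and large $n$. In the chart $\bar No$, a derivative of order $p$ at $o$ along root directions has weight $\rho-\lambda+\mu$, where $\mu$ is a sum of $p$ positive roots. So the components of $j_o^rJ_w$ have weights in $\rho-w\lambda+\cR$, and these cosets are distinct. Each $j_o^rJ_w$ is surjective. It follows that $\beta^r$ is surjective.

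Let $u\neq0$ have weight $\nu$ and vanish on $\naaa^jV$. Its support is $N$-invariant, hence a union of Bruhat cells. Let $Nwo$ be a cell of maximal dimension in the support. Put $N_w=N\cap w\bar Nw^{-1}$ and $\bar N_w=\bar N\cap w\bar Nw^{-1}$. In the chart $(n,\bar n)\mapsto n\bar nwo$ defined on $N_w\times\bar N_w$ the cell is $N_w\times\{1\}$. Restrict $u$ to the complement of the other cells of its support, and apply root vectors of $\naaa$ as long as the result is non-zero. We reach a non-zero $\naaa$-invariant distribution supported on the cell, with weight in $\nu+\cR$. By $N_w$-invariance it is the product of the Haar measure of $N_w$ with a distribution supported at $1\in\bar N_w$. All weights of such products lie in $w(\rho-\lambda)+\cR$. Thus
$$\nu\in\rho-w\lambda+\cR\ .$$

The functional $u'=u\circ J_w^{-1}$ on $H_\infty^{\sigma^w,w\lambda}$ also has weight $\nu$, and it is also annihilated by $\naaa^j$. We apply the preceding argument to $u'$. By the second genericity condition the only possible cell is $\{o\}$. So $u'$ is a combination of derivatives at $o$. Write $\nu=\rho-w\lambda+\mu$. The order of $u'$ is at most the height of $\mu$.

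Applying fewer than $j$ root vectors to $u'$ gives a non-zero $\naaa$-invariant functional supported at $o$. Its weight is $\rho-w\lambda+\mu'$, where $\mu-\mu'$ is a sum of fewer than $j$ positive roots. By Frobenius reciprocity there is a non-zero $G$-map $H_\infty^{\sigma^w,w\lambda}\to H_\infty^{\tau,w\lambda-\mu'}$ for some $\tau$. Comparing the Casimir eigenvalues, we get $\mu'=0$ from the third genericity condition. Hence $u'$ has order at most $jh_0$, and $u$ vanishes on $\ker\beta^{jh_0}$.

The annihilator of $\naaa^jV$ is finite dimensional, so it is spanned by functionals which have a weight. Since $\naaa^jV$ is closed, the Hahn--Banach theorem gives

\begin{lem}\label{jacquet}
For generic $\lambda$ the map $\beta^r$ is surjective for all $r$, and $\ker\beta^{r}\subset\naaa^jV$ for $r\ge jh_0$.
\end{lem}

Choose a finite dimensional subspace of $V$ on which $\beta^r$ is bijective for one generic $\lambda$. Inverting $\beta^r$ on this subspace gives a meromorphic right inverse $\iota^r$ of $\beta^r$.

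Let $O'\supset\overline O$ be a larger ball. Choose $\omega$ such that $\pi(\gamma^{-1})$ and $\pi(a_\gamma^{-1})$ have norm at most $C\omega^{|\gamma|}$ on $C^0$ for $\lambda\in O'$. For root vectors $X_1,\dots,X_j\in\naaa$ and smooth $v,h$, Assumption \ref{anosov} gives
$$|\langle\pi(a_\gamma^{-1})X_1\cdots X_jv,h\rangle|\le C_je^{-cj|\gamma|}\,|\langle\pi(a_\gamma^{-1})v,X_j\cdots X_1h\rangle|\ .$$
Fix $j$ with $\omega e^{-cj}\le(2b)^{-1}$, and put $r=jh_0$. Let $q\not\equiv0$ be holomorphic near $\overline{O'}$ and such that $qJ$, $q\iota^r$ and $q\iota^r\beta^r$ are holomorphic there. For fixed smooth $v,h$ and $\gamma\ne1$ the functions
$$u_\gamma(\lambda)=\frac1{|\gamma|}\log\big|q(\lambda)\langle\pi(a_\gamma^{-1})(1-\iota^r\beta^r)v,h\rangle\big|$$
are plurisubharmonic and uniformly bounded above on $O'$. By Lemma \ref{jacquet} and the choice of $j$,
$$\limsup_{|\gamma|\to\infty}u_\gamma(\lambda)\le-\log(2b)\qquad\mbox{for almost every }\lambda\in O'\ .$$
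By dominated convergence, $\int_{O'}\max(u_\gamma+\log(2b),0)$ tends to zero. The sub-mean value inequality then gives $u_\gamma\le-\log b$ on all of $O$, for all but finitely many $\gamma$.

We now let $v$ and $h$ vary. The uniform boundedness principle for bilinear forms on Fr\'echet spaces provides an $m$ with
$$\|q(\lambda)\pi(a_\gamma^{-1})(1-\iota^r\beta^r)v\|_{-m}\le Cb^{-|\gamma|}\|v\|_m\ ,\qquad\lambda\in O,\ \gamma\in\Gamma\ .$$
Apply this to $\pi(k_\gamma^{-1})v$, and estimate the part $\iota^r\beta^r\pi(k_\gamma^{-1})v$ in $C^0$. The result is

\begin{lem}\label{key}
Locally uniformly in $\lambda\in O\setminus\{q=0\}$ we have, for all $v\in V$ and $\gamma\in\Gamma$,
$$\|\pi(\gamma^{-1})v\|_{-m}\le C\big(b^{-|\gamma|}\|v\|_m+\omega^{|\gamma|}\,|j^r_{y_\gamma}Jv|\big)\ .$$
\end{lem}

We use this lemma to produce admissible families. Let $c$ be the constant of Lemma \ref{contr}(2), and choose $r'>r$ with $\omega e^{-c(r'-r)}\le b^{-1}$. Replace $q$ by a multiple which also clears the denominator of $\iota^{r'}$, and put $U=O\setminus\{q=0\}$. The following estimates are locally uniform on $U$.

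Let $l>r'$ be at least as large as the numbers $l_0$ belonging to the representations $\sigma^w$. For a tuple $\psi=(\psi_w)$ of $C^l$-sections of the bundles $V((\sigma^w)_{w\lambda})$ put
$$v_\gamma\psi:=\pi(k_\gamma)\,\iota^{r'}j_o^{r'}\pi(k_\gamma^{-1})\psi\in V\ ,\qquad T_\gamma\psi:=\pi(\gamma^{-1})v_\gamma\psi\in C^{-m}\ .$$
Then $Jv_\gamma\psi$ and $\psi$ have the same $r'$-jet at $y_\gamma$. Every $C^p$-norm of $v_\gamma\psi$ and of $Jv_\gamma\psi$ is at most $C_p\|\psi\|_l$. Condition (b) of Definition \ref{adm} is clear. To check (a), write
$$T_{g\gamma}\psi-T_\gamma\pi(g^{-1})\psi=\pi(\gamma^{-1})v\ ,\qquad v=\pi(g^{-1})v_{g\gamma}\psi-v_\gamma\pi(g^{-1})\psi\ .$$
We have
$$Jv=\pi(g^{-1})\big(Jv_{g\gamma}\psi-\psi\big)-\big(Jv_\gamma\pi(g^{-1})\psi-\pi(g^{-1})\psi\big)\ .$$
The second term has vanishing $r'$-jet at $y_\gamma$. The first has vanishing $r'$-jet at $g^{-1}y_{g\gamma}$, and this point lies within $C_ge^{-c|\gamma|}$ of $y_\gamma$. Taylor's formula gives $|j^r_{y_\gamma}Jv|\le C_ge^{-c(r'-r)|\gamma|}\|\psi\|_l$. Now (a) follows from Lemma \ref{key}.

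Hence for each $w$ the restriction $T^w_\gamma$ of $T_\gamma$ to the $w$-th component is an admissible family in the parameter $\nu=w\lambda\in wU\subset O$. Let $\Sigma_w$ be its sum (\ref{sum}), and let $d_w$ be the denominator.

Choose $m'\ge m$ such that $qJ:C^{m'}\to C^l$ is bounded uniformly on $O$. For $f\in V$ the tuple $J(f-v_\gamma Jf)$ has vanishing $r$-jet at $y_\gamma$. By Lemma \ref{key},
$$\|\pi(\gamma^{-1})f-T_\gamma Jf\|_{-m}\le Cb^{-|\gamma|}\|f\|_{m'}\ .$$
Thus, as maps $C^{m'}\to C^{-m}$,
\begin{equation}\label{formula}
\Pi(z,\lambda)=\sum_\gamma z^{|\gamma|}\big(\pi(\gamma^{-1})-T_\gamma J\big)+\sum_{w\in W}\Sigma_w(z,w\lambda)J_w\ ,
\end{equation}
and the first sum converges absolutely for $|z|<2$. Put $d(z,\lambda)=\prod_wd_w(z,w\lambda)$. Then $d(0,\cdot)=1$ and $d(1,\cdot)\not\equiv0$. On $\{|z|<2\}\times U$ we have $\Pi(z,\lambda)=\Phi+\Psi/d$, with $\Phi,\Psi$ holomorphic and $\Psi$ of rank at most some number $n_0$.

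The zeros of $q$ cause no singularities. Indeed, the Taylor coefficients of $d\,\Pi$ at $z=0$ are holomorphic on all of $O$, and the Taylor series converges locally uniformly on $\{|z|<2\}\times U$. Every point of $O$ is the centre of a small complex disc whose boundary lies in $U$, and the same is true of the nearby parallel discs. By the maximum principle the series converges locally uniformly on $\{|z|<2\}\times O$. So $d\,\Pi$ is holomorphic there. As $O$ was arbitrarily large, the Abel sum exists.

We determine the nature of its singularities near a point $\lambda_0\in O$. Choose a circle $|z|=\varrho\in(1,2)$ on which $d(\cdot,\lambda_0)$ has no zero. For $\lambda$ near $\lambda_0$ the function $d(\cdot,\lambda)$ has a constant number $n_1$ of zeros inside the circle, counted with multiplicity. If $d(1,\lambda)\neq0$, then
$$\Pi(1,\lambda)=\frac1{2\pi i}\int_{|z|=\varrho}\frac{\Pi(z,\lambda)}{z-1}\,dz-\sum_{d(\zeta,\lambda)=0,\ |\zeta|<\varrho}\operatorname{Res}_{z=\zeta}\frac{\Pi(z,\lambda)}{z-1}\ .$$
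The integral is holomorphic in $\lambda$. For $\lambda\in U$ the sum is a linear combination of at most $n_1$ operators $\partial_z^p\Psi(\zeta,\lambda)$ with $p<n_1$. Such a derivative is a limit of finite differences of $p+1$ values of $\Psi$, so its rank is at most $(p+1)n_0$. Consequently $d(1,\lambda)$ times the sum is a holomorphic family whose rank is at most $n_1^2n_0$ on a dense set, and hence everywhere. The singularities are therefore finite dimensional.

To prove invariance, let $g\in\Gamma$. We compose (\ref{formula}) at $z=1$ with $\pi(g^{-1})$, commute $\pi(g^{-1})$ with $J$, and insert (\ref{shift}) for each $w$. This gives
$$\Pi\,\pi(g^{-1})=\sum_\gamma\big(\pi((g\gamma)^{-1})-T_{g\gamma}J\big)+\sum_w\Sigma_w(1,w\lambda)J_w=\Pi\ .$$
Transposition gives $\pi(g)\Pi=\Pi$. The relation $J_w\Pi(z,\lambda)=\Pi(z,w\lambda)J_w$ holds for small $z$, and it continues to $z=1$.

It remains to remove the choices. For two generating sets we can take the same $T_\gamma$, by choosing $O$, $r$ and $r'$ large enough for both. At $z=1$ the first term of (\ref{formula}) is an absolutely convergent sum, and each $\Sigma_w$ is the continuation of one. So $\Pi$ does not depend on $\cS$. If $\chi'$ is a second cut-off function, then
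$$\chi\phi=\sum_g\pi(g)\big((\chi\circ g)\chi'\phi\big)\ ,\qquad\chi'\phi=\sum_g(\chi\circ g)\chi'\phi\ ,$$
with finitely many non-zero terms. Hence $\Pi(\chi\phi)=\Pi(\chi'\phi)$. Together with the end of Section \ref{sec1} this proves our main result.

\begin{theorem}\label{main}
Let $G$ be any connected linear real semisimple Lie group, and let $\Gamma\subset G$ be Borel Anosov.
\begin{enumerate}
\item The Abel sum $\Pi:H^{\sigma,\lambda}_\infty\to{}^\Gamma H^{\sigma,\lambda}_{-\infty}$ exists and is meromorphic on all of $\aca$, with finite dimensional singularities. It is independent of the generating set, and
$$\Pi\circ\pi(g)=\Pi\quad(g\in\Gamma)\ ,\qquad J_w\circ\Pi=\Pi\circ J_w\quad(w\in W)\ .$$
\item For every $\Omega$ as in Assumption \ref{dom}, the formula $\ext(\phi):=\Pi(\chi\phi)$ defines a meromorphic family
$$\ext:C^\infty(B,V_B(\sigma_\lambda))\to{}^\Gamma H^{\sigma,\lambda}_{-\infty}\ ,\qquad\lambda\in\aca\ ,$$
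with finite dimensional singularities. It is independent of $\chi$ and satisfies $\res\circ\ext=\id$. It equals (\ref{series}) at every regular $\lambda$ at which that series converges absolutely on test sections.
\end{enumerate}
\end{theorem}

By Proposition \ref{trans}, $\Pi f$ is smooth on $\Omega_0$, and $\ext$ extends to the distributions $\phi$ whose singular support lies in $\Gamma\backslash(\Omega\cap\Omega_0)$.

\section{Eisenstein series}\label{sec5}

\begin{ddd}
For $f\in H_\infty^{\sigma,\lambda}$ and $h\in H_\infty^{\tilde\sigma,-\lambda}$ define $E(\lambda,f,h)\in C^\infty(\Gamma\backslash G)$ by
$$E(\lambda,f,h)(g):=\langle\Pi f,\pi(g)h\rangle\ .$$
\end{ddd}

For $f=\chi\phi$ and $K$-finite $h$ these functions are the components of the Poisson transforms of $\ext(\phi)$. They are therefore the Eisenstein series of \cite{BO95}. In the setting of Theorem \ref{rankone} the section $\phi$ may be any distribution. In all ranks we define the scattering matrices by (\ref{scat}). Let $J_w^t$ denote the transpose of $J_w$. Theorems \ref{rankone} and \ref{main} give at once

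\begin{prop}\label{eis}
The Eisenstein series are meromorphic on $\aca$ with finite dimensional singularities, and
$$E(w\lambda,J_wf,h)=E(\lambda,f,J_w^th)\ ,\qquad w\in W\ .$$
The scattering matrices $S_w:C^\infty(B,V_B(\sigma_\lambda))\to C^{-\infty}(B,V_B((\sigma^w)_{w\lambda}))$ are meromorphic on $\aca$, with finite dimensional singularities wherever $J_w$ is holomorphic. In the setting of Theorem \ref{rankone} we also have $E(w\lambda,\chi S_w\phi,h)=E(\lambda,\chi\phi,J^t_wh)$.
\end{prop}

In higher rank we do not know that $S_w\phi$ lies in the domain of $\ext$, so even the meaning of $S_{w_1}S_{w_2}$ needs an argument. We can supply one for small groups. Let $\Xi(g)=\langle\pi^{1,0}(g)1,1\rangle$ be the Harish-Chandra function. Assume that $\sum_\gamma\Xi(\gamma)<\infty$ and that $\Omega$ has full measure in $\partial X$.

For imaginary $\lambda$ we have $|\pi(\gamma)f|\le\|f\|_0\,\pi^{1,0}(\gamma)1$, and unfolding gives
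$$\int_B\Big(\sum_\gamma\pi^{1,0}(\gamma)1\Big)^2=\sum_\gamma\Xi(\gamma)<\infty\ .$$
Therefore $\bar f=\sum_\gamma\pi(\gamma)f$ converges to an $L^2$-section on $B$. If $\lambda$ is also regular, then $\bar f=\res\,\Pi f$, and unfolding gives
\begin{equation}\label{planch}
(\bar f_1,\bar f_2)_{L^2(B)}=\sum_\gamma(\pi(\gamma)f_1,f_2)=(\Pi f_1,f_2)\ .
\end{equation}
The operator $J_w$ is unitary and commutes with $\pi(\gamma)$. So $\bar f\mapsto\overline{J_wf}$ is a well-defined isometry with dense domain and dense range. Taking $f=\chi\phi$ shows that it extends $S_w$. These isometries inherit the composition law of the $J_w$.

Moreover, (\ref{planch}) shows that $\res\,\Pi f=0$ implies $\Pi f=0$. A meromorphic family on $\aca$ is determined by its values on an open subset of $i\aaaa^*$. So the same implication holds for families $f_\lambda$ which are meromorphic on $\aca$. We can thus put $\ext(\res\,\Pi f_\lambda):=\Pi f_\lambda$, and then $S_w(\res\,\Pi f_\lambda)=\res\,\Pi J_wf_\lambda$.

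\begin{prop}\label{unit}
Assume that $\sum_\gamma\Xi(\gamma)<\infty$ and that $\Omega$ has full measure. For almost every imaginary $\lambda$ the scattering matrices extend to unitary operators between the spaces of $L^2$-sections on $B$, and $S_{w_1w_2}=S_{w_1}S_{w_2}$. On the meromorphic families $\res\,\Pi f_\lambda$, which include all meromorphic families of smooth sections on $B$, this identity and $J_w\circ\ext=\ext\circ S_w$ hold on all of $\aca$.
\end{prop}

We do not know whether the last assertion holds in higher rank without the condition on $\Xi$.

\section{Counterexamples}\label{sec6}

We now drop Assumption \ref{anosov}. First let $G$ be any group of real rank at least two. Choose $H\ne0$ on a wall of the closed positive chamber. Let $G_H$ be its centralizer, and let $\bar N_H\subset\bar N$ correspond to the roots which are negative on $H$. The orbit $Z=G_Ho=(K\cap G_H)/M$ has positive dimension, and $\bar N_H\times Z$ embeds as an open set $\mathcal U\subset\partial X$.

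Choose a circle subgroup of $K\cap G_H$ which acts non-trivially on $Z$, and an element $k_0$ generating a dense subgroup of this circle. Put $\gamma=k_0\exp H$. It acts on $\mathcal U$ by $(\bar n,x)\mapsto(\gamma\bar n\gamma^{-1},k_0x)$, which is a contraction in the first variable. Hence $\Gamma=\langle\gamma\rangle$ and $\Omega=\mathcal U\setminus Z$ satisfy Assumption \ref{dom}.

There is a smooth function $h\ne0$ on $Z$ with $h(k_0x)=\zeta h(x)$, where $|\zeta|=1$ and $\zeta$ is not a root of unity. For $j\ge1$ define a section $v$ of $V(1_{-\lambda})$ over $\mathcal U$ by $v(\bar nk)=h(k)^j$, where $\bar n\in\bar N_H$ and $k\in K\cap G_H$. It is $\Gamma$-invariant if
\begin{equation}\label{bad}
e^{(\lambda+\rho)(H)}=\zeta^j\ .
\end{equation}
Let $\theta\in C_c^\infty(\mathcal U)$ be equal to $1$ near $Z$. Then $\theta_1=\theta-\theta\circ\gamma$ lies in $C_c^\infty(\Omega)$, and $\sum_n\theta_1\circ\gamma^n=-1$ on $\Omega$. If (\ref{bad}) holds and $u\in{}^\Gamma H^{1,\lambda}_{-\infty}$ restricts to $\phi$, then
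$$0=\langle u,\theta v-\pi(\gamma^{-1})(\theta v)\rangle=\langle u,\theta_1v\rangle=-\int_B\phi\,v\ .$$
So for these $\lambda$ some smooth $\phi$ has no invariant extension. As $j$ varies, the solutions of (\ref{bad}) are dense in the real hyperplane $\Ree(\lambda+\rho)(H)=0$. The polar set of a meromorphic family is closed and cannot contain a real hyperplane. This proves

\begin{prop}\label{counter1}
Every $G$ of real rank at least two contains a cyclic group satisfying Assumption \ref{dom} for which $\res$ has no meromorphic right inverse on $\aca$, even on smooth sections.
\end{prop}

Next let $G=SO_0(3,1)$, and let $\Gamma$ be a totally degenerate closed surface group without parabolics \cite{Be}. Its domain of discontinuity $\Omega$ covers a closed surface, so Assumption \ref{dom} holds. The series $\sum_\gamma e^{-s\dist(K,\gamma K)}$ has abscissa of convergence $2$, since the quotient manifold is tame and not geometrically finite \cite{Bo,Can,BJ}.

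Let $\phi$ be the delta distribution at the image of $x\in\Omega$, and write $\lambda+\rho=s\alpha$, where $\alpha$ is the positive root. Pairing (\ref{series}) with the constant section gives the Dirichlet series $\sum_\gamma|\gamma'(x)|^s$. Because $x\in\Omega$, the derivative $|\gamma'(x)|$ is comparable to $e^{-\dist(K,\gamma K)}$, so the abscissa is again $2$. By Landau's theorem $s=2$ is a singular point. On the other hand the series converges at $s=2$, because the translates of a small disc around $x$ are disjoint and have finite total area. So the singular point is not a pole.

\begin{prop}\label{counter2}
There is a group $\Gamma\subset SO_0(3,1)$ satisfying Assumption \ref{dom} for which (\ref{series}) has no meromorphic continuation to $\aca$.
\end{prop}

The groups $SO_0(n,2)$ and $SO_0(3,1)$ belong to series. Thus Theorem 3.1 of \cite{BO95} needs an additional hypothesis on $\Gamma$, such as the one made in \cite{BO00}.

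Finally, Theorem \ref{main} cannot be extended to all distributions. Let $G=SL(2,\mathbb R)\times SL(2,\mathbb R)$, and let $\Gamma$ be generated by $\gamma(x_1,x_2)=(x_1/t,tx_2)$, $t>1$. This group is Borel Anosov, and $\Omega=\{x_1\ne0,\infty\}$ satisfies Assumption \ref{dom}. In the affine chart take $f=f_1(x_1)f_2(x_2)$, where $f_1$ has compact support and equals $1$ near $0$, and $f_2\neq0$ is supported in $(1,t)$. For $x_1$ near $1$ and small $x_2\ne0$ the series for $\Pi f$ is locally finite, and
$$\Pi f=\sum_{n>0}c_\lambda^n\,f_2(t^nx_2)\ ,\qquad c_\lambda\ne0\ .$$
The terms have disjoint supports, and their $l$-th derivatives have size $|c_\lambda t^l|^n$. So $\Pi f$ is not smooth on $\Omega$ for any regular $\lambda$. Since $\res\circ\Pi$ is the transpose of $\ext$ for the dual parameter, $\ext$ has no continuous extension to $C^{-\infty}(B,V_B(1_{-\lambda}))$.

\bigskip
\noindent{\bf Historical remarks}\\
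The extension map, the definition (\ref{scat}) and the passage from them to Eisenstein series are due to Bunke and Olbrich \cite{BO95}. For functions on real hyperbolic manifolds the continuation goes back to Patterson, Mandouvalos, Perry, and Mazzeo and Melrose; references are collected in \cite{BO00}. For the classical rank one spaces Theorem \ref{rankone} is contained in \cite{BO00}. Groups with cusps, which we do not treat, are studied in \cite{BO99} and \cite{GM}. The Cayley plane is excluded in \cite{BO99}, and for $\delta_\Gamma\ge0$ in \cite{BO00}, because the method embeds $X$ into a larger symmetric space. Delarue and Hilgert \cite{DH} expected this exclusion to be unnecessary and announced that they would return to it. We know of no earlier proof.

In higher rank the closest work is that of Guedes Bonthonneau, Lefeuvre and Weich \cite{GLW}. For Anosov groups of any type they use microlocal analysis of the Weyl chamber flow to continue multivariate zeta functions and the scalar Poincar\'e series which generalize $\sum_\gamma e^{-s\dist(K,\gamma K)}$. We do not use their results. Theorem \ref{main} concerns sums of arbitrary smooth matrix coefficients, in which one exponent for each element of $W$ is present at the same time. We know of no earlier valid continuation of the extension map or of the Eisenstein series for these groups.

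Several of our tools are borrowed. Transfer operators on Cannon's graph were applied to Poincar\'e series by Pollicott and Sharp \cite{PS}. Lemma \ref{fred} is a form of Ruelle's estimate for expanding maps \cite{Ru}. Lemma \ref{uniq} rests on Sullivan's expansion property \cite{Su}. Lemma \ref{jacquet} is in substance the known description of the Jacquet module of a generic principal series, obtained by Bruhat's method, and the uniformity argument after it is Hartogs' lemma.

\end{document}
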